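\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\newtheorem{thm}{\indent Theorem}[section]
\newtheorem{lem}[thm]{\indent Lemma}
\newtheorem{prop}[thm]{\indent Proposition}
\newtheorem{rmk}{{\indent\bf Remark}}[section]
\newtheorem*{problem}{\indent Problem}
\newcommand{\bbr}{{\mathbb R}}
\newcommand{\bbs}{{\mathbb S}}
\newcommand{\bbb}{{\mathbb B}}
\newcommand{\bbm}{{\mathbb M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\sub}[1]{\vskip0.1in\noindent\textbf{#1}\par}
\numberwithin{equation}{section}

\begin{document}

\title[Enclosed convex surfaces with maximal affine area]{Uniqueness of enclosed convex surfaces with maximal affine area}
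\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem of maximizing the affine area
\[
\cA(L)=\int_{\partial L}\kappa^{1/4}\,dA
\]
among the convex bodies $L$ contained in a given convex body $K\subset\bbr^3$. We prove that the maximizer is unique for every $K$, and that it satisfies a stability estimate with an absolute constant. This settles B\'ar\'any's uniqueness problem in $\bbr^3$. We also show that an ovaloid in $K$ is the maximizer if and only if its affine mean curvature is nonnegative and vanishes away from $\partial K$. As an application, we prove that random points in convex position in $K$ have a limit shape.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%
\section{Introduction}

Global uniqueness questions for the affine area functional have a long history in affine differential geometry; see \cite{Bl,Cal,LSZH,TW3}. This paper concerns closed convex surfaces that maximize the affine area inside a given container. The affine area of a convex body $L\subset\bbr^{n+1}$ is
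\be\label{1.1}
\cA(L):=\int_{\partial L}\kappa^{\frac1{n+2}}\,dA,
\ee
where $\kappa$ is the Gauss-Kronecker curvature, which exists almost everywhere. For the graph of a smooth function $f$ with positive definite Hessian, the Euler-Lagrange equation of (\ref{1.1}) is the \emph{affine maximal equation}
\be\label{1.2}
\sum_{i,j=1}^nf^{ij}\bigl[(\det(f_{kl}))^a\bigr]_{ij}=0,\qquad a=-\tfrac{n+1}{n+2}.
\ee
It states that the affine mean curvature $H$ vanishes. Calabi \cite{Cal} showed that the second variation at a hypersurface with $H=0$ is negative if the hypersurface is a graph or if $n=2$.

Complete solutions of (\ref{1.2}) are by now well understood. For $n=2$ they are elliptic paraboloids, by the theorems of Trudinger and Wang \cite{TW1} and of Li and Jia \cite{LJ}. Sun, Xing and Xu \cite{SXX} determined all exponents $a$ for which this conclusion holds under completeness of the Calabi metric. The recent preprints \cite{O1,O2} treat the Euclidean complete case for $3\leq n\leq10$. For hypersurfaces with prescribed boundary, see \cite{TW2}.

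No closed hypersurface is affine maximal, because dilations increase $\cA$. The corresponding problem for closed hypersurfaces is therefore a constrained one: given a convex body $K$, solve
\be\label{1.3}
\max\{\cA(L)\;|\;L\subset K,\ L\hbox{ a convex body}\}.
\ee
Maximizers exist since $\cA$ is upper semicontinuous \cite{Lu}. B\'ar\'any was led to (\ref{1.3}) by the study of convex lattice polygons and of Sylvester's problem, and he solved it in the plane.

\begin{thm}[\cite{B1,B2}]\label{T1}
For every convex body $K\subset\bbr^2$, the problem (\ref{1.3}) has exactly one maximizer. The convex hull of $N$ independent uniform points of $K$, conditioned to be in convex position, converges to this maximizer in probability as $N\to\infty$.
\end{thm}

Uniqueness in the plane follows from the concavity of the affine perimeter under Minkowski addition. In higher dimensions this concavity fails, and less is known. Sheng, Trudinger and Wang \cite{STW} proved that maximizers in $\bbr^3$ are of class $C^{1,\alpha}$, and of class $C^{1,1}$ for uniformly convex containers. A theorem going back to Winternitz states that $K$ is itself a maximizer if it is of elliptic type, for example if all its affine principal curvatures are positive. Schneider \cite{S1} proved that it is then the only one. To our knowledge, the following problem has remained open in every dimension $n+1\geq3$.

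\begin{problem}[see \cite{B4,S1}]
Does (\ref{1.3}) have a unique maximizer for every convex body $K\subset\bbr^{n+1}$? Do random points in convex position in $K$ have a limit shape?
\end{problem}

We answer both questions for surfaces in $\bbr^3$. We replace the constraint $L\subset K$ by a logarithmic barrier for the support function. A version of Calabi's second variation formula, valid for arbitrary $H$, shows that this barrier absorbs the only term of unfavourable sign. A count of saddle points gives a Korn type inequality, which makes the second variation negative uniformly in $K$. The continuity method then shows that the barrier functional has exactly one critical point whose affine area is not small. A separate regularity argument identifies this point as a global maximum. Removing the barrier, we obtain the following result, in which $V$ denotes volume and $\triangle$ the symmetric difference.

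\begin{thm}\label{T2}
For every convex body $K\subset\bbr^3$, the problem (\ref{1.3}) has exactly one maximizer $K_*$. Moreover, there is an absolute constant $c>0$ such that every convex body $L\subset K$ satisfies
\be\label{1.4}
\cA(K_*)-\cA(L)\geq c\,V(K)^{\frac12}\left(\frac{V(L\triangle K_*)}{V(K)}\right)^4.
\ee
\end{thm}

No smoothness, strict convexity or symmetry of $K$ is assumed. By an \emph{ovaloid} we mean a convex body in $\bbr^3$ whose boundary is smooth and has positive Gaussian curvature. For ovaloids, the first order conditions for (\ref{1.3}) turn out to be sufficient.

\begin{thm}\label{T3}
Let $L$ be an ovaloid contained in a convex body $K\subset\bbr^3$. Then $L=K_*$ if and only if
\be\label{1.5}
H\geq0\ \hbox{ on }\partial L,\qquad H=0\ \hbox{ on }\partial L\setminus\partial K.
\ee
In particular, an ovaloid has larger affine area than every other convex body inside it if and only if its affine mean curvature is nonnegative.
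\end{thm}

The last assertion is the sharp form of Winternitz's theorem for ovaloids. Finally, let $p_N(K)$ be the probability that $N$ independent uniform points of $K$ are in convex position, that is, are the vertices of their convex hull. For $K\subset\bbr^3$, B\'ar\'any \cite{B3} proved that
\be\label{1.6}
c_1\leq N\,p_N(K)^{1/N}\leq c_2
\ee
for all large $N$, with absolute constants $c_1,c_2>0$. Theorem \ref{T2} allows us to extend the second half of Theorem \ref{T1} as well.

\begin{thm}\label{T4}
There is an absolute constant $c_*>0$ such that, for every convex body $K\subset\bbr^3$,
\be\label{1.7}
\lim_{N\to\infty}N\,p_N(K)^{1/N}=c_*\,\frac{\cA(K_*)^2}{V(K)}.
\ee
Moreover, let $\eta>0$ and condition the $N$ points to be in convex position. Then the probability that their convex hull has Hausdorff distance at least $\eta$ from $K_*$ tends to zero exponentially fast.
\end{thm}

In Section 2 we fix notation and collect some known facts. Section 3 contains the second variation formula and the Korn type inequality. Theorems \ref{T2} and \ref{T3} are proved in Section 4, and Theorem \ref{T4} in Section 5.

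%%%%%%%%%%%%%%%%
\section{Preliminaries}

We describe ovaloids by their support functions. Our references are \cite{LSZH} for affine differential geometry and \cite{S2} for convex bodies. We write $\bbb_r$ for the closed ball of radius $r$ about the origin of $\bbr^3$. In Sections 2--4, the letters $c$ and $C$ denote positive absolute constants that may change from line to line.

\sub{2.1. Equiaffine geometry of ovaloids}

Let $g_0$, $\grad_0$ and $d\sigma$ be the metric, gradient and area element of the unit sphere $\bbs^2$. Subscripts $i,j,k$ denote covariant derivatives in an orthonormal frame of $g_0$. For a function $\psi$ on $\bbs^2$, set
\[
W_\psi:=(\psi_{ij}+\psi\delta_{ij}).
\]
Let $L$ be an ovaloid with support function $h$. Then $W_h>0$, and $\partial L$ is parametrized by $X(u)=\grad_0h+hu$, $u\in\bbs^2$, with $dX=W_h$. Put
\be\label{2.1}
D:=\det W_h,\qquad \rho:=D^{-\frac14}.
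\ee
The \emph{Blaschke metric}, its area element and the outer \emph{affine normal} are
\be\label{2.2}
G=\rho^{-1}W_h,\qquad dV_G=\rho^{-3}d\sigma,\qquad \xi=\grad_0\rho+\rho u,
\ee
and $\cA(L)=\int dV_G$. All integrals without a domain are taken over $\bbs^2$. The symbols $\grad$, $\dv$, $\Delta$ and the norms of tensors refer to $G$.

The induced connection $\nabla$ and the affine shape operator $B$ are defined by
\be\label{2.3}
\nabla^2X=-G\,\xi,\qquad d\xi=dX\circ B.
\ee
Thus $B=W_h^{-1}W_\rho$. We set $H:=\frac12\tr B$ and $\mathring B:=B-HI$, so that $H=1$ on the unit sphere. Self-adjoint endomorphisms are identified with symmetric bilinear forms by means of $G$. Let $\nabla^*$ be the connection conjugate to $\nabla$ with respect to $G$. Both connections are torsion free and preserve $dV_G$. The Gauss and Codazzi equations give
\be\label{2.4}
{\rm Ric}^\nabla=HG-\mathring B,\qquad {\rm Ric}^{\nabla^*}=HG+\mathring B,\qquad (\nabla_UB)Z=(\nabla_ZB)U.
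\ee

\sub{2.2. The affine area and related identities}

The linearization of $h\mapsto D$ is the operator
\be\label{2.5}
\cD\psi:=D\tr(W_h^{-1}W_\psi).
\ee
It is elliptic and self-adjoint with respect to $d\sigma$. By a classical theorem of Hilbert, its kernel consists of the linear functions; see \cite{N}. Note that $\cD h=2D$, $\cD\rho=2HD$ and $\cD1=\tr W_h\geq2\sqrt D$. Along the variation $h+t\psi$, we have at $t=0$
\be\label{2.6}
\cA'=\tfrac34\int\psi\,\cD\rho\,d\sigma,\qquad V'=\int\psi D\,d\sigma,\qquad V''=\int\psi\,\cD\psi\,d\sigma.
\ee

We set $\cA=0$ on compact convex sets without interior. The following facts can be found in \cite{Lu,N} and Chapters 8 and 10 of \cite{S2}.
\begin{enumerate}
\item The functional $\cA$ is upper semicontinuous in the Hausdorff metric and satisfies $\cA^2\leq12\pi V$. An affine map with Jacobian $j$ multiplies it by $|j|^{1/2}$.
\item For every convex body, $\cA=\int D^{3/4}d\sigma$, where $D$ is the density of the absolutely continuous part of the surface area measure.
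\item Every smooth $D>0$ with $\int Du\,d\sigma=0$ belongs to an ovaloid, unique up to translation. If surface area measures converge weakly to that of a convex body, then the bodies converge to it after translations.
\end{enumerate}
Let $\Theta_\eta$, $\eta>0$, be the heat semigroup of $\bbs^2$. It maps each linear function to a positive multiple of itself.

\begin{lem}\label{L21}
Every convex body $L\subset\bbr^3$ is a limit of ovaloids $L_\eta$ with $\cA(L_\eta)\geq\cA(L)$.
\end{lem}

\textbf{Proof.} Apply $\Theta_\eta$ to the surface area measure of $L$ and use (3). By (2) and Jensen's inequality, $\cA(L_\eta)\geq\int(\Theta_\eta D)^{3/4}d\sigma\geq\cA(L)$. \hfill$\Box$

\begin{lem}\label{L22}
Let $L$ be an ovaloid and $s\in\bbr$. Set $m:=\frac34\cD\rho+sD$ and $\Gamma:=\frac12\cA(L)+sV(L)$. Then, for every $3\times3$ matrix $T$ and every $b\in\bbr^3$,
\be\label{2.7}
\int m\;u\cdot(TX+b)\,d\sigma=\Gamma\tr T.
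\ee
If $m\geq0$ and $L$ contains a ball of radius $r$, then $\int m\,d\sigma\leq3\Gamma/r$.
\end{lem}

\textbf{Proof.} Under the maps $x\mapsto x+t(Tx+b)$, the support function has derivative $u\cdot(TX+b)$ at $t=0$. Computing the derivative of $\cA+sV$ from (\ref{2.6}) and from (1) gives (\ref{2.7}). For the last assertion, take $T=I$ and let $-b$ be the centre of the ball. \hfill$\Box$

The next lemma uses the auxiliary function of Tso \cite{Tso}.

\begin{lem}\label{L23}
Let $L\subset\bbb_{10}$ contain a ball of radius $2r$, and suppose that $h\in C^2$ and $W_h>0$. Let $\psi\in C^2(\bbs^2)$ satisfy $\cD\psi\geq-2D$ and $\max\psi\geq20$. Then there is a point at which
\be\label{2.8}
\psi\geq\tfrac r{20}\max\psi,\qquad D\geq\tfrac{r^2}4.
\ee
\end{lem}

\textbf{Proof.} Let $x_0$ be the centre of the ball. The function $h_0:=h-x_0\cdot u-r$ takes values in $[r,20]$. Hence $\lambda:=\max(\psi/h_0)\geq\frac1{20}\max\psi\geq1$. At a point where this maximum is attained, $\psi\geq\lambda r$ and $W_\psi\leq\lambda(W_h-rI)$. Therefore
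\[
-2\leq\tr(W_h^{-1}W_\psi)\leq\lambda(2-r\tr W_h^{-1}),
\]
and so $2D^{-1/2}\leq\tr W_h^{-1}\leq4/r$. \hfill$\Box$

\sub{2.3. Theorems of Caffarelli and Guti\'errez}

Extend $h$ and $\psi$ homogeneously of degree one, and let $\tilde h(y)$ and $\tilde\psi(y)$ be their restrictions to a tangent plane of $\bbs^2$. Then
\[
\det(\tilde h_{ij})=(1+|y|^2)^{-2}D,\qquad \sum\tilde h^{ij}\tilde\psi_{ij}=D^{-1}\cD\psi.
\]
In two variables, a positive lower bound for the determinant and a gradient bound control the modulus of strict convexity. The interior estimates of \cite{Caf} and \cite{CG} thus take the following form. For the strict convexity and the inhomogeneous version of \cite{CG}, see \cite{TW2,TW3}.

\begin{thm}[\cite{Caf,CG}]\label{T24}
Let $L\subset\bbb_{10}$ be an ovaloid with $M^{-1}\leq D\leq M$.
\begin{enumerate}
\item There are $\gamma\in(0,1)$ and $C_M$, depending only on $M$, such that
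\[
\|\psi\|_{C^\gamma}\leq C_M\left(\|\psi\|_\infty+\|\cD\psi\|_\infty\right),\qquad\psi\in C^\infty(\bbs^2).
\]
\item For $\gamma\in(0,1)$, the norm $\|h\|_{C^{2,\gamma}}$ is bounded in terms of $M$, $\gamma$ and $\|D\|_{C^\gamma}$.
\end{enumerate}
\end{thm}

%%%%%%%%%%%%%%%%
\section{The second variation in dimension two}

This section contains the two ingredients of the proof that are special to surfaces. Let $L$ be an ovaloid. For a smooth function $\phi$, both $\nabla^2\phi$ and $\nabla^{*2}\phi$ have trace $\Delta\phi$. We denote their trace-free parts by
\be\label{3.1}
P:=\nabla^2\phi-\tfrac12(\Delta\phi)G,\qquad P^*:=\nabla^{*2}\phi-\tfrac12(\Delta\phi)G.
\ee

\sub{3.1. A formula for the second variation}

Where $H=0$, the following identity reduces to Calabi's theorem on affine maximal surfaces \cite{Cal}. We need the exact form of the terms involving $H$.

\begin{prop}\label{P31}
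Let $\psi\in C^\infty(\bbs^2)$ and $\phi:=\psi/\rho$. Along the variation $h+t\psi$, we have at $t=0$
\be\label{3.2}
\cA''=-\int\Bigl(\tfrac3{16}|P|^2+\tfrac3{16}|P^*+2\phi\mathring B|^2+\tfrac38H|\grad\phi|^2-\tfrac34H^2\phi^2\Bigr)dV_G
\ee
and
\be\label{3.3}
V''=\int\bigl(2H\phi^2-|\grad\phi|^2\bigr)dV_G.
\ee
\end{prop}

\textbf{Proof.} Put $Z:=\grad\phi$ and $Y:=\phi\xi+dX(Z)$. By (\ref{2.3}), $dY=dX\circ(\nabla Z+\phi B)$. Thus $u\cdot Y=\psi$ and $u\cdot dY=0$, which forces $Y=\grad_0\psi+\psi u$ and $dY=W_\psi$. By conjugacy, $\nabla Z$ corresponds to $\nabla^{*2}\phi$ and $\nabla^*Z$ corresponds to $\nabla^2\phi$. Hence $M:=W_h^{-1}W_\psi$ has trace and trace-free part
\be\label{3.4}
\tr M=\Delta\phi+2H\phi,\qquad \mathring M=P^*+\phi\mathring B.
\ee
Since $V''=\int\phi\tr M\,dV_G$, this proves (\ref{3.3}).

Differentiating $\int\det(I+tM)^{3/4}dV_G$ twice and using $2\det M=\frac12(\tr M)^2-|\mathring M|^2$, we obtain
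\be\label{3.5}
\tfrac43\cA''=\int\Bigl(\tfrac14(\tr M)^2-|\mathring M|^2\Bigr)dV_G.
\ee
With all integrals taken against $dV_G$, set
\[
I_1:=\int(\Delta\phi)^2,\qquad I_2:=\int\mathring B(Z,Z),\qquad I_3:=\int\phi^2|\mathring B|^2,
\]
\[
I_4:=\int H|Z|^2,\qquad I_5:=\int H\phi\Delta\phi.
\]
A torsion free connection preserving $dV_G$ satisfies
\[
\dv(\nabla_ZZ-Z\dv Z)=\tr\bigl((\nabla Z)^2\bigr)-(\dv Z)^2+{\rm Ric}(Z,Z).
\]
We integrate this identity for $\nabla$ and for $\nabla^*$. By (\ref{2.4}),
\be\label{3.6}
\int|P^*|^2=\tfrac12I_1+I_2-I_4,\qquad \int|P|^2=\tfrac12I_1-I_2-I_4.
\ee
The Codazzi equation gives $\dv(\mathring BU)=U(H)+\tr(\mathring B\,\nabla U)$ for every vector field $U$. Taking $U=\phi Z$ and integrating, we find
\be\label{3.7}
\int\phi\langle\mathring B,P^*\rangle=-I_2+I_4+I_5.
\ee
Equations (\ref{3.4})--(\ref{3.7}) yield
\[
\tfrac43\cA''=-\tfrac14I_1+I_2-I_3-I_4-I_5+\int H^2\phi^2
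\]
and
\[
\tfrac14\int\bigl(|P|^2+|P^*+2\phi\mathring B|^2\bigr)=\tfrac14I_1-I_2+I_3+\tfrac12I_4+I_5.
\]
Adding these two identities proves (\ref{3.2}). \hfill$\Box$

\sub{3.2. A Korn type inequality}

By (\ref{2.3}), $P$ vanishes when $\phi$ is an affine function of $X$. We need a quantitative converse whose constant involves no derivatives of the curvature. The idea comes from the theorem of Chern and Lashof \cite{CL} that a sphere of minimal total absolute curvature lies in a three-dimensional subspace. We apply their count of critical points to the graph of $\phi$ in $\bbr^4$.

\begin{prop}\label{P32}
Let $L\subset\bbb_{10}$ be an ovaloid whose width in every direction is at least $\frac14$. Then every smooth function $\phi$ satisfies
\be\label{3.8}
\min_{a\in\bbr,\ p\in\bbr^3}\|\phi-a-p\cdot X\|_\infty^2\leq C\int\rho\,|P|^2dV_G.
\ee
\end{prop}

\textbf{Proof.} After subtracting an affine function of $X$ and scaling, we may assume that the minimum equals $1$ and is attained at $a=0$, $p=0$. For $p\in\bbr^3$, set $F_p:=p\cdot X-\phi$. Then $|\phi|\leq1$, and every $F_p$ has oscillation at least $2$.

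For $u\in\bbs^2$, the set of $p$ for which $u$ is a critical point of $F_p$ is a line $\Lambda_u$ parallel to $u$. By (\ref{2.3}), the Hessian of $F_p$ at such a point is $-(p\cdot\xi+\frac12\Delta\phi)G-P$. Since $u\cdot\xi=\rho$, we can parametrize $\Lambda_u$ by $\Pi(u,t)=p_0(u)+tu$, with $p_0$ smooth, so that this Hessian equals $-(tW_h+P)$. Differentiating $\Pi\cdot dX=d\phi$ in $u$ gives
\[
d\Pi(U)\cdot dX(U')=(tW_h+P)(U,U').
\]
Hence the Jacobian of $\Pi:\bbs^2\times\bbr\to\bbr^3$ is
\be\label{3.9}
\det(tI+W_h^{-1}P)=t^2-b^2,\qquad b^2:=\tfrac12\rho^{-2}|P|^2.
\ee

By Sard's theorem, $F_p$ is a Morse function for almost every $p$. Its saddle points correspond to $t^2<b^2$. Let $N_1(p)$ be their number. Call a critical point \emph{intermediate} if it is neither a global maximum point nor a global minimum point, and let $N_0(p)$ be the number of intermediate critical points. A Morse function on $\bbs^2$ has $N_1+2$ local extrema, at least two of which are global. Thus
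\be\label{3.10}
N_0(p)\leq2N_1(p)\qquad\hbox{for almost every }p.
\ee

We claim that if $\Lambda_u$ meets $\bbb_1$, then $\Lambda_u\cap\bbb_{90}$ contains a segment of length $\frac1{20}$ along which $u$ is intermediate. Take $p\in\Lambda_u\cap\bbb_1$ and write
\[
F_{p+tu}(v)-F_{p+tu}(u)=g(v)-t\,d(v),\qquad v\in\bbs^2,
\]
where $g:=F_p-F_p(u)$ and $d(v):=u\cdot(X(u)-X(v))$. Here $|g|\leq22$, $0\leq d\leq20$ and $d(-u)\geq\frac14$. Put $t_0:=g(-u)/d(-u)$, so that $|t_0|\leq88$. The function $g-t_0d$ has oscillation at least $2$. If it is at least $1$ at some point $v$, then for $t_0<t<t_0+\frac1{20}$ the function $g-td$ is positive at $v$ and negative at $-u$. Otherwise it is at most $-1$ somewhere, and we argue in the same way for $t_0-\frac1{20}<t<t_0$. This proves the claim.

The Jacobian (\ref{3.9}) is a quadratic polynomial in $t$. By the equivalence of norms on such polynomials, the integral of its absolute value over $\Lambda_u\cap\bbb_1$ is at most $C$ times the integral over the segment in the claim. The map $\Pi$ is onto, because every $F_p$ has a critical point. The area formula and (\ref{3.10}) now give
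\[
\begin{aligned}
V(\bbb_1)&\leq\int\!\!\int_{\Lambda_u\cap\bbb_1}|t^2-b^2|\,dt\,d\sigma
\leq C\int_{\bbb_{90}}N_0\,dp\leq2C\int_{\bbb_{90}}N_1\,dp\\
&=2C\int\!\!\int_{\Lambda_u\cap\bbb_{90}}(b^2-t^2)_+\,dt\,d\sigma
\leq360\,C\int b^2d\sigma.
\end{aligned}
\]
Since $b^2d\sigma=\frac12\rho|P|^2dV_G$, this is (\ref{3.8}). \hfill$\Box$

%%%%%%%%%%%%%%%%
\section{Uniqueness and characterization of the maximizer}

We first study the critical points of a barrier functional and then compare them with arbitrary convex bodies. The functional contains two small perturbation terms, which will serve to distinguish between maximizers.

\sub{4.1. The barrier functional and its critical points}

Let $\omega_0>0$ be a sufficiently small absolute constant, and fix $0<\omega\leq\omega_0$. We consider data $(\eps,k,s,\zeta)$, where $\eps,s\in\bbr$, $k,\zeta\in C^\infty(\bbs^2)$ and
\be\label{4.1}
0<\eps\leq\omega,\qquad \tfrac12\leq k\leq9,\qquad 0\leq s\leq\omega,\qquad 0\leq\zeta\leq\omega.
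\ee
For a convex body $L$ with support function $h<k$, define
\be\label{4.2}
J(L):=\cA(L)+sV(L)+\int\bigl(\eps\ln(k-h)-\zeta h\bigr)d\sigma.
\ee
By (\ref{2.6}), the Euler-Lagrange equation of $J$ is
\be\label{4.3}
\tfrac34\cD\rho+sD=m,\qquad m:=\frac\eps{k-h}+\zeta.
\ee
A \emph{large critical point} is an ovaloid with $h<k$ that solves (\ref{4.3}) and satisfies $\cA(L)>\sqrt\omega$.

\begin{lem}\label{L41}
A large critical point has width at least $\frac14$ in every direction, and
\be\label{4.4}
\rho\leq C,\qquad \cA(L)\geq c,\qquad c\leq\int m\,d\sigma\leq C.
\ee
\end{lem}

\textbf{Proof.} Let $w$ be the width in the direction $e\in\bbs^2$. Take $T=w^{-1}e\otimes e$ and choose $b$ so that $TL+b$ is the segment $[-\frac e2,\frac e2]$. Since $m>0$ and $k\geq\frac12$, Lemma \ref{L22} gives
\[
\frac\Gamma w\leq\int mk\,d\sigma=3\Gamma+\int m(k-h)\,d\sigma\leq3\Gamma+C\omega.
\]
As $\Gamma\geq\frac12\sqrt\omega$, we get $w\geq\frac14$ if $\omega_0$ is small. The distance from the centroid to a supporting plane is at least a quarter of the corresponding width, so $L$ contains a ball of radius $\frac1{16}$. Lemma \ref{L23}, applied with $\psi=\rho=D^{-1/4}$, gives $\rho\leq C$. Hence $\cA(L)=\int\rho^{-3}d\sigma\geq c$. Finally, Lemma \ref{L22} and $h\leq9$ give $\frac13\Gamma\leq\int m\,d\sigma\leq48\Gamma$. \hfill$\Box$

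\begin{prop}\label{P42}
Let $L$ be a large critical point, and let $-Q(\psi)$ be the second derivative of $J$ along $h+t\psi$ at $t=0$. Then
\be\label{4.5}
Q(\psi)\geq c\,\|\psi\|_\infty^2,\qquad\psi\in C^\infty(\bbs^2).
\ee
\end{prop}

\textbf{Proof.} Put $\phi:=\psi/\rho$ and
\[
E_1:=\int|P|^2dV_G,\qquad E_2:=\int m^2\psi^2d\sigma.
\]
By Proposition \ref{P31},
\[
\begin{aligned}
Q(\psi)\geq{}&\tfrac3{16}E_1+\int\bigl(\tfrac38H+s\bigr)|\grad\phi|^2dV_G\\
&-\int\bigl(\tfrac34H^2+2sH\bigr)\phi^2dV_G+\frac1\eps\int(m-\zeta)^2\psi^2d\sigma.
\end{aligned}
\]
Equation (\ref{4.3}) reads $\frac32H+s=m\rho^4$. Hence $\frac38H+s\geq0$, and
\[
\tfrac34H^2+2sH\leq\bigl(\tfrac32H+s\bigr)^2=m^2\rho^8.
\]
The third term on the right is therefore at least $-\int m^2\rho^3\psi^2d\sigma\geq-C_1E_2$, with $C_1$ absolute. We may assume $\eps^{-1}\geq2(C_1+1)$. Using $(m-\zeta)^2\geq\frac12m^2-\zeta^2$, we obtain
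\be\label{4.6}
Q(\psi)\geq\tfrac3{16}E_1+E_2-C\omega^2\|\psi\|_\infty^2.
\ee

By Proposition \ref{P32} and Lemma \ref{L41}, there is a function $l=a+p\cdot X$ with $\|\phi-l\|_\infty\leq C\sqrt{E_1}$. Since $\int\rho^{-3}d\sigma=\cA(L)\leq C$,
\[
\int m|\phi|\,d\sigma\leq\sqrt{E_2}\Bigl(\int\rho^{-2}d\sigma\Bigr)^{\frac12}\leq C\sqrt{E_2}.
\]
Together with (\ref{4.4}), these estimates give $\int m|l|\,d\sigma\leq C\sqrt{E_1+E_2}$. On the other hand, (\ref{2.7}) shows that $\int m\,l\,u\,d\sigma=\Gamma p$. As $\Gamma\geq c$, we get $|p|\leq C\sqrt{E_1+E_2}$. As $\int m\,d\sigma\geq c$, the same bound follows for $|a|$. Consequently,
\[
\|\psi\|_\infty^2\leq C\|\phi\|_\infty^2\leq C(E_1+E_2).
\]
Inserting this into (\ref{4.6}) proves (\ref{4.5}) for small $\omega_0$. \hfill$\Box$

\begin{prop}\label{P43}
For all data satisfying (\ref{4.1}), there is exactly one large critical point. For fixed $\eps$, it depends smoothly on $(k,s,\zeta)$ along line segments.
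\end{prop}

\textbf{Proof.} Fix $\eps$ and let $(k,s,\zeta)$ run through a compact segment. We first show that the corresponding large critical points form a compact set in $C^\infty(\bbs^2)$.

Let $k-h$ attain its minimum $\delta$ at $u_0$. Since $W_h>0$, the Hessian of $k-h$ is bounded above. Thus
\be\label{4.7}
(k-h)(u)\leq\delta+C_k\,{\rm dist}(u,u_0)^2,
\ee
where $C_k$ depends only on $\|k\|_{C^2}$. The function ${\rm dist}(\cdot,u_0)^{-2}$ is not integrable on $\bbs^2$, whereas $\eps\int(k-h)^{-1}d\sigma\leq C$ by (\ref{4.4}). Hence $\delta$ is bounded below and $m$ is bounded above along the segment. At a minimum point of $\rho$,
\[
\tfrac43m\geq\cD\rho\geq\rho\tr W_h\geq2\rho^{-1}.
\]
Together with (\ref{4.4}), this bounds $D$ from above and below. Theorem \ref{T24} now bounds $\rho$ in $C^\gamma$ and $h$ in $C^{2,\gamma}$. Schauder estimates, applied alternately to (\ref{4.3}) and to $\det W_h=\rho^{-4}$, bound all higher derivatives. Limits are again large, since $\cA\geq c>\sqrt{\omega_0}$. This proves compactness.

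The linearization of (\ref{4.3}) in $h$ is a self-adjoint elliptic operator of fourth order with quadratic form $-Q$. It is invertible by Proposition \ref{P42}. By compactness and the implicit function theorem, the number of large critical points is finite and constant along the segment, and each of them varies smoothly.

It remains to compute this number for $k\equiv1$, $s=0$ and $\zeta\equiv0$. The connected group $SO(3)$ acts on the finite set of large critical points, so each of them is a ball $\bbb_t$. For $\bbb_t$, equation (\ref{4.3}) becomes $\frac32\sqrt t\,(1-t)=\eps$. It has two roots. One is $O(\eps^2)$ and does not give a large critical point. The other is close to $1$ and does. \hfill$\Box$

\sub{4.2. Global maximality}

A maximizer of $J$ is not known in advance to be smooth, so the next result requires a separate argument. We take the curvature function as the unknown. A similar use of an adjoint equation, for problems with prescribed determinant, appears in Le and Savin \cite{LS}.

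\begin{prop}\label{P44}
The large critical point maximizes $J$ among all convex bodies with $h<k$.
\end{prop}

\textbf{Proof.} Let $L'$ be an ovaloid with $h_{L'}<k$. By Lemma \ref{L21} and Proposition \ref{P43}, it suffices to find a large critical point $L$ with $J(L)\geq J(L')$.

Choose $0<\tau<\min\{\frac14,\min(k-h_{L'})\}$ small, depending on $\eps$ and $k$. Let $\ell$ be a smooth concave function on $\bbr$ that equals $\ln$ on $[\tau,\infty)$. Next choose $\Lambda$ large, depending on $\ell$ and $L'$. The required sizes will be clear from the proof. For $\eta>0$, consider the pairs $(g,L)$ in which $g$ is a measurable function, $L\subset\bbb_{10}$ is an ovaloid, and
\be\label{4.8}
\Lambda^{-4}\leq g\leq\Lambda^4,\qquad\int gu\,d\sigma=0,\qquad D=\Theta_\eta g.
\ee
On these pairs we maximize
\[
\tilde J(g,L):=\int g^{\frac34}d\sigma+sV(L)+\int\bigl(\eps\ell(k-h)-\zeta h\bigr)d\sigma.
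\]
A maximizer $(g,L)$ exists by weak compactness and the concavity of $g^{3/4}$. Testing with the curvature functions of $\bbb_{1/4}$ and of $L'$ gives
\be\label{4.9}
\max\tilde J\geq\tfrac\pi2-C\omega\geq1,\qquad\liminf_{\eta\to0}\,\max\tilde J\geq J(L').
\ee
Hence $\cA(L)\geq\int g^{3/4}d\sigma\geq\frac12$. Since $\cA^2\leq12\pi V$ and $L\subset\bbb_{10}$, the body $L$ contains a ball of radius $2r$, with $r>0$ absolute. Moreover, $h\leq\frac{19}2$. Otherwise $k-h\leq-\frac14$, and thus $\ell(k-h)\leq-\frac1{4\tau}$, on a set of measure at least $c$. This contradicts (\ref{4.9}) for small $\tau$. So the constraint $L\subset\bbb_{10}$ is not active.

\emph{Step 1. The optimality condition.} Put $m:=\eps\ell'(k-h)+\zeta$. Then $0<m\leq M$, where $M$ is independent of $\Lambda$ and $\eta$. Translating $L$ shows that $\int mu\,d\sigma=0$. Since also $\int Du\,d\sigma=0$, there is a smooth $\psi$, unique up to a linear function, with
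\be\label{4.10}
\tfrac34\cD\psi+sD=m.
\ee
Let $g_1$ satisfy the first two conditions in (\ref{4.8}). By the implicit function theorem, the variation $g+t(g_1-g)$ is realized by support functions whose derivative $\dot h$ at $t=0$ solves $\cD\dot h=\Theta_\eta(g_1-g)$. Maximality and (\ref{4.10}) give
\[
\int\bigl(g^{-\frac14}-\Theta_\eta\psi\bigr)(g_1-g)\,d\sigma\leq0.
\]
As $g_1$ ranges over all functions with $\Lambda^{-4}\leq g_1\leq\Lambda^4$, the vectors $\int g_1u\,d\sigma$ fill a neighbourhood of $0$. Hence the constraint $\int g_1u\,d\sigma=0$ admits a Lagrange multiplier, which we absorb by adding a linear function to $\psi$. We conclude that
\be\label{4.11}
g^{-\frac14}=\chi(\Theta_\eta\psi),\qquad\chi(t):=\min\{\max\{t,\Lambda^{-1}\},\Lambda\}.
\ee

\emph{Step 2. The limit $\eta\to0$.} We claim that $\|\psi\|_\infty$ stays bounded. If not, Theorem \ref{T24} shows that $\psi/\|\psi\|_\infty$ converges uniformly, along a sequence, to some $\psi_0\not\equiv0$. Suppose that $\max\psi_0>0$. The points given by Lemma \ref{L23} then accumulate at a point where $\psi_0>0$. By (\ref{4.11}), $g=\Lambda^{-4}$ in a fixed neighbourhood of that point for small $\eta$, so $D\to\Lambda^{-4}$ locally uniformly there. This contradicts (\ref{2.8}) for large $\Lambda$. Thus $\psi_0\leq0$. But $D\geq\Lambda^{-4}$, and
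\[
2\int\psi D\,d\sigma=\int h\,\cD\psi\,d\sigma
\]
is bounded. Hence $\psi_0\equiv0$, which proves the claim.

By Theorem \ref{T24} and (\ref{4.11}), the functions $\psi$, $g$ and $D$ are bounded in $C^\gamma$, and $h$ is bounded in $C^{2,\gamma}$. By the Schauder estimates, so is $\psi$. Passing to a limit and keeping the notation, we obtain $h,\psi\in C^{2,\gamma}$ that satisfy (\ref{4.10}) and
\be\label{4.12}
D=\chi(\psi)^{-4},\qquad\tilde J(D,L)\geq J(L'),\qquad\cA(L)\geq\tfrac12.
\ee

\emph{Step 3. Removing the truncations.} If $\max\psi\geq\Lambda$, then Lemma \ref{L23} gives a point at which $\frac{r^2}4\leq D\leq(\frac{r\Lambda}{20})^{-4}$. This is impossible for large $\Lambda$.

Suppose next that $v:=\Lambda^{-1}-\psi$ is positive somewhere. On the open set $\{v>0\}$ we have $D=\Lambda^4$. Hence $h$ is smooth there, $\tr W_h\geq2\Lambda^2$, and
\[
\cD v\geq2\Lambda-\tfrac43M>0.
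\]
We use a two-dimensional device from Remark 4.1 of \cite{TW2}. Write $(W^{ij})=W_h^{-1}$ and $q:=\frac12|X|^2$, and sum over repeated indices. Since $D$ is constant and $\tr W_h^{-1}=D^{-1}\tr W_h$, we have on $\{v>0\}$
\[
W^{ij}v_{ij}\geq-\Lambda^{-4}v\tr W_h,\qquad W^{ij}q_{ij}=\tr W_h-2h.
\]
Also $q_i=(W_h)_{ij}h_j$, so $W^{ij}q_iq_j\leq100\tr W_h$. At a maximum point of $\ln v+\frac q{200}$ we therefore get
\[
0\geq W^{ij}\Bigl(\ln v+\frac q{200}\Bigr)_{ij}\geq\Bigl(\frac1{400}-\Lambda^{-4}\Bigr)\tr W_h-\frac1{10}.
\]
This is again impossible for large $\Lambda$. Thus $\chi(\psi)=\psi$, that is, $\psi=\rho$. By elliptic regularity, $L$ is an ovaloid.

Finally, Lemma \ref{L22} gives $\int m\,d\sigma\leq C$. If $\min(k-h)\leq\tau$, then (\ref{4.7}) and the concavity of $\ell$ imply
\[
m(u)\geq\eps\bigl(\tau+C_k\,{\rm dist}(u,u_0)^2\bigr)^{-1},
\]
a contradiction for small $\tau$. Hence $\ell(k-h)=\ln(k-h)$. By (\ref{4.10}) and (\ref{4.12}), $L$ is a large critical point with $J(L)\geq J(L')$. \hfill$\Box$

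\sub{4.3. Proof of Theorem \ref{T2}}

The statement is affinely invariant, so by John's theorem we may assume $\bbb_1\subset K\subset\bbb_3$. Take $\omega=\omega_0$. For large $j$, put $\eps=\frac1j$ and choose a smooth $k$ with $\frac1j\leq k-h_K\leq\frac2j$. Let $K_j$ be the large critical point for the data $(\eps,k,0,0)$. By Lemma \ref{L41}, a subsequence converges to a convex body $K_*\subset K$.

Fix $s$ and $\zeta$ as in (\ref{4.1}). For $0\leq t\leq1$, let $L_t$ be the large critical point for $(\eps,k,ts,t\zeta)$, with support function $h_t$ and critical value $\Phi(t)$. Then $L_0=K_j$ and
\[
\Phi'(t)=sV(L_t)-\int\zeta h_t\,d\sigma.
\]
Differentiating (\ref{4.3}) in $t$ and testing with $\dot h_t$, we obtain
\[
\Phi''(t)=\int(sD-\zeta)\dot h_t\,d\sigma=Q(\dot h_t).
\]
The middle expression is at most $C(s+\|\zeta\|_2)\|\dot h_t\|_\infty$, where $\|\cdot\|_2$ is the norm of $L^2(d\sigma)$. By Proposition \ref{P42},
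\be\label{4.13}
\Phi''(t)\leq C\bigl(s^2+\|\zeta\|_2^2\bigr).
\ee

Let $L\subset K$ be a convex body, and let $J$ be the functional with data $(\eps,k,s,\zeta)$. Since $\Phi(0)+\Phi'(0)=J(K_j)$, Proposition \ref{P44} and (\ref{4.13}) give
\[
J(L)\leq\Phi(1)\leq J(K_j)+C\bigl(s^2+\|\zeta\|_2^2\bigr).
\]
The logarithmic term is at least $-\frac{4\pi}j\ln j$ on the left and at most $\frac Cj$ on the right. Letting $j\to\infty$ and using the upper semicontinuity of $\cA$, we find
\be\label{4.14}
\begin{aligned}
\cA(K_*)-\cA(L)\geq{}&s\bigl(V(L)-V(K_*)\bigr)+\int\zeta\,(h_{K_*}-h_L)\,d\sigma\\
&-C\bigl(s^2+\|\zeta\|_2^2\bigr).
\end{aligned}
\ee
The body $K_*$ does not depend on $L$, $s$ or $\zeta$. By approximation, (\ref{4.14}) holds for every continuous $\zeta$ with $0\leq\zeta\leq\omega_0$. Take $s=c(V(L)-V(K_*))_+$ and $\zeta=c(h_{K_*}-h_L)_+$ with $c$ small. Then
\be\label{4.15}
\cA(K_*)-\cA(L)\geq c\bigl(V(L)-V(K_*)\bigr)_+^2+c\,\|(h_{K_*}-h_L)_+\|_2^2.
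\ee

Put $\mu:=\max(h_{K_*}-h_L)_+$. The support functions are uniformly Lipschitz, so $\|(h_{K_*}-h_L)_+\|_2^2\geq c\mu^4$. Since $K_*\subset L+\bbb_\mu$, we also have $V(K_*\setminus L)\leq C\mu$. Hence
\[
V(L\triangle K_*)=2V(K_*\setminus L)+V(L)-V(K_*)\leq C\mu+\bigl(V(L)-V(K_*)\bigr)_+.
\]
Combined with (\ref{4.15}), this gives (\ref{1.4}). In particular, $K_*$ is the unique maximizer. \hfill$\Box$

\sub{4.4. Proof of Theorem \ref{T3}}

Put $m:=\frac34\cD\rho=\frac32HD$. A point $X(u)$ lies on $\partial K$ exactly when $h(u)=h_K(u)$. If $L=K_*$, then (\ref{1.5}) follows from (\ref{2.6}), using first $\psi\leq0$ and then arbitrary $\psi$ supported in $\{h<h_K\}$.

Conversely, assume (\ref{1.5}) and $\bbb_1\subset K\subset\bbb_3$. We shall realize a small perturbation of $L$ as a large critical point. Let $L_t\subset L$ be the smooth short time solution of the affine normal flow $\partial_th=-\rho$ starting from $L$; see \cite{An}. Then $\partial_t\rho=\frac12H\rho$. Differentiating $2H=\tr(W_h^{-1}W_\rho)$ and using (\ref{3.4}), we obtain
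\[
\partial_tH=\tfrac14\Delta H+\tfrac12\bigl(|B|^2+H^2\bigr).
\]
By (\ref{2.7}), $H\not\equiv0$. The strong maximum principle shows that the function $m_t$ associated with $L_t$ is positive for $t>0$.

Fix $\omega\leq\omega_0$ with $\sqrt\omega<\cA(L)$, and let $0<\tau\leq\frac\omega3$. Take $t>0$ so small that $|h_t-h|<\tau$, $|m_t-m|<\tau$ and $\cA(L_t)>\sqrt\omega$. Choose a smooth $\mu$ with $(m-2\tau)_+\leq\mu\leq(m-\tau)_+$. Then $0<m_t-\mu\leq3\tau$. For small $\eps>0$, set
\[
k:=h_t+\frac{\eps}{\mu+\eps/6},\qquad s:=0,\qquad\zeta:=m_t-\mu-\frac\eps6.
\]
Where $\mu>0$ we have $h=h_K$ by (\ref{1.5}), and where $\mu=0$ we have $k=h_t+6\geq3$. Thus $h_K-\tau\leq k\leq9$. The data satisfy (\ref{4.1}), and $L_t$ is their large critical point. The support function of $(1-2\tau)K_*$ is at most $k-\tau$. By Proposition \ref{P44},
\[
(1-2\tau)^{\frac32}\cA(K_*)+4\pi\eps\ln\tau\leq\cA(L_t)+C(\eps+\tau).
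\]
Letting $\eps$, $t$ and $\tau$ tend to zero in this order gives $\cA(K_*)\leq\cA(L)$. By Theorem \ref{T2}, $L=K_*$. \hfill$\Box$

%%%%%%%%%%%%%%%%
\section{The limit shape of random points in convex position}

We show that the affine area governs the exponential growth of the volume of configurations in convex position. Theorem \ref{T2} then singles out the limit shape. In this section $C$ may depend on the convex body under consideration, but not on $\delta$ or $\lambda$.

\sub{5.1. Configurations near a convex surface}

For $\lambda>0$ and a measurable family $\mathcal F$ of finite subsets of $\bbr^3$, set
\be\label{5.1}
\bbm_\lambda(\mathcal F):=\sum_{N\geq0}\frac{\lambda^N}{N!}\,{\rm vol}_{3N}\bigl\{(x_1,\ldots,x_N)\;\big|\;\{x_1,\ldots,x_N\}\in\mathcal F\bigr\}.
\ee
This is the unnormalized Poisson measure. We disregard the null family of sets with four coplanar points. Thus a finite subset of a convex surface counts as being in convex position. We use three properties.
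\begin{enumerate}
\item[(a)] The measure $\bbm_\lambda$ factorizes over disjoint regions. In particular, suppose that each member of $\mathcal F$ lies in $U_1\cup\dots\cup U_j$ and meets $U_i$ in a member of $\mathcal F_i$, where $\mathcal F_i$ is closed under taking subsets. Then $\bbm_\lambda(\mathcal F)\leq\prod_i\bbm_\lambda(\mathcal F_i)$.
\item[(b)] If $T$ is an invertible affine map with Jacobian $j$, then $\bbm_\lambda(T\mathcal F)=\bbm_{|j|\lambda}(\mathcal F)$.
\item[(c)] The sets in convex position in a parallelepiped $U$ have measure at most $\exp(C\sqrt{\lambda V(U)})$. Indeed, by (\ref{1.6}) the $N$-th term in (\ref{5.1}) is at most $(C\lambda V(U))^N/(N!)^2$.
\end{enumerate}

Let $S:=[-\frac12,\frac12]^2$ and $q(y):=\frac12|y|^2$. For small $\delta>0$, let $\cP_\delta$ consist of the finite subsets of graphs of convex functions $g$ on $S$ with $|g-q|\leq\delta$. Define
\be\label{5.2}
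\beta_\delta:=\limsup_{\lambda\to\infty}\lambda^{-\frac12}\ln\bbm_\lambda(\cP_\delta),\qquad\beta:=\lim_{\delta\downarrow0}\beta_\delta.
\ee
By (c) and monotonicity in $\delta$, we have $0\leq\beta\leq\beta_\delta<\infty$.

Let $f$ be a convex function with tangent plane $l_0$ at $y_0$, let $A$ be a positive definite $2\times2$ matrix, and let $r>0$. The affine map
\be\label{5.3}
(y,t)\longmapsto\bigl(z,\;l_0(z)+r^2t\bigr),\qquad z=y_0+rA^{-\frac12}y,
\ee
carries $S$ to a parallelogram $R$ centred at $y_0$. The square root of its Jacobian is $(\det A)^{1/4}|R|$. We call $(y,t)$ the \emph{normalized coordinates} of $R$.

For a family $\mathcal U$ of compact convex sets, let $Z_\lambda(\mathcal U)$ be the $\bbm_\lambda$-measure of the vertex sets of the polytopes in $\mathcal U$.

\begin{lem}\label{L51}
For every compact convex set $L$ and every $\eta>0$, there is a Hausdorff neighbourhood $\mathcal U$ of $L$ such that
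\[
\limsup_{\lambda\to\infty}\lambda^{-\frac12}\ln Z_\lambda(\mathcal U)\leq\beta\cA(L)+\eta.
\]
\end{lem}

\textbf{Proof.} If $L$ has no interior, apply (c) to a thin parallelepiped. Otherwise, cover $\partial L$ by finitely many compact pieces that overlap in null sets. We arrange that each piece is, in suitable coordinates, the graph over a compact set $E$ of a function $f$ that is convex and Lipschitz near $E$.

Let $f''$ be the Alexandrov Hessian. Almost every $y_0\in E$ is a point of twice differentiability of $f$ and a Lebesgue point of $1_E(\det f'')^{1/4}$. We distinguish two kinds of such points.

If $A:=f''(y_0)>0$, consider the parallelogram $R$ in (\ref{5.3}). For small $r$, we have $|f-q|\leq\frac\delta2$ on $S$ in normalized coordinates, and
\[
(\det A)^{\frac14}|R|\leq\int_{R\cap E}(\det f'')^{\frac14}dy+\delta|R|.
\]
We cover the graph over the interior of $R$ by the open region $\{|t-q|<\delta\}$.

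If $\det f''(y_0)=0$, let $R$ be a square of side $r$ centred at $y_0$, with a side parallel to a null direction. Cut it into $j$ equal strips parallel to that side. For small $r$, the graph over each strip lies in an open parallelepiped of volume at most $C_{y_0}r^4j^{-3}$. We choose $j$, before $r$, so large that the square roots of these volumes add up to at most $\delta|R|$.

By Vitali's theorem, the interiors of finitely many disjoint sets $R$ cover $E$ up to a compact set $E'$ with $|E'|<\delta$. Cover $E'$ by squares of a fine grid of mesh $r$, with total area at most $2\delta$. Let $t_i$ be $r^2$ plus the mass of the distributional Laplacian of $f$ on the disc of radius $2r$ about the centre of the $i$-th square. Then $\sum t_i\leq C$. On that square, $f$ differs from a supporting plane at the centre by at most $Ct_i$, by convexity and the divergence theorem. The graph over $E'$ is thus covered by open parallelepipeds $U_i$ with
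\[
\sum\sqrt{V(U_i)}\leq C\sum r\sqrt{t_i}\leq C\Bigl(\sum r^2\Bigr)^{\frac12}\Bigl(\sum t_i\Bigr)^{\frac12}\leq C\sqrt\delta.
\]

We have obtained a finite open cover of $\partial L$. If a polytope is close enough to $L$, its boundary lies in the union of this cover. Moreover, its vertices in a region of the first kind form a member of $\cP_\delta$ in normalized coordinates. By (a), (b) and (c), the upper limit in the lemma is at most $\beta_\delta(\cA(L)+C\delta)+C\sqrt\delta$. It remains to take $\delta$ small. \hfill$\Box$

\begin{lem}\label{L52}
Let $\mathcal K$ be the family of compact convex subsets of $K$. Then
\[
\liminf_{\lambda\to\infty}\lambda^{-\frac12}\ln Z_\lambda(\mathcal K)\geq\beta\cA(K_*).
\]
\end{lem}

\textbf{Proof.} By Lemma \ref{L21}, it suffices to prove the lower bound $\beta\cA(L)$ for an ovaloid $L$ in the interior of $K$. Fix $\lambda_0$ with $\ln\bbm_{\lambda_0}(\cP_\delta)\geq(\beta-\delta)\sqrt{\lambda_0}$. Let $\cP'_\delta\subset\cP_\delta$ consist of the sets whose projection to $S$ has distance at least $10\sqrt\delta$ from $\partial S$. Applying (a) and (c) to the four omitted strips gives
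\be\label{5.4}
\ln\bbm_{\lambda_0}(\cP'_\delta)\geq\bigl(\beta-C\delta^{\frac14}\bigr)\sqrt{\lambda_0}.
\ee

Choose finitely many disjoint compact pieces of $\partial L$ whose total affine area is at least $\cA(L)-\delta$. We arrange that each is the graph of a function $f$ over a square $E$, with $(1-\delta)A\leq f''\leq(1+\delta)A$ for a constant matrix $A$. For large $\lambda$, choose $r$ so that (\ref{5.3}) has Jacobian $\lambda_0/\lambda$. Then $E$ contains
\[
(1-o(1))\,(\det A)^{\frac14}|E|\sqrt{\lambda/\lambda_0}
\]
parallelograms $R$ with disjoint interiors. Over each of them, in each piece, place an arbitrary member of $\cP'_\delta$ in normalized coordinates.

We claim that the union of these sets is in convex position for large $\lambda$. We work in the normalized coordinates of one parallelogram. There $f''\geq\frac12I$, and $|f-q|\leq\delta$ on $S$. All points placed on the same piece lie within vertical distance $2\delta$ of the graph of $f$. Let $(y,g(y))$ be a point placed over our parallelogram, and let $l$ be a supporting affine function of $g$ at $y$. The function $F:=f-l$ satisfies $F\geq-2\delta$ on $S$ and $F(y)\leq2\delta$. If $|y'-y|=10\sqrt\delta$, then $y'\in S$, and uniform convexity gives
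\[
F(y')\geq2F\bigl(\tfrac{y+y'}2\bigr)-F(y)+\tfrac18|y'-y|^2>2\delta.
\]
By convexity, $F>2\delta$ at all points farther from $y$. Hence the graph of $l$ lies below all points placed on this piece. In the original coordinates, this plane is within $o(1)$ of a tangent plane of the piece. Since $L$ is strictly convex and the pieces are compact and disjoint, it also lies below the points placed on the other pieces. This proves the claim.

For large $\lambda$ all these points lie in $K$. By (a), (b) and (\ref{5.4}), the lower limit in the lemma is at least $\beta\cA(L)-C\delta^{1/4}$. Now let $\delta\to0$. \hfill$\Box$

\sub{5.2. Proof of Theorem \ref{T4}}

Write $V=V(K)$, $p_N=p_N(K)$ and $b:=\beta\cA(K_*)$. The family $\mathcal K$ is compact, so Lemmas \ref{L51} and \ref{L52} give
\be\label{5.5}
\sum_{N}\frac{(\lambda V)^N}{N!}\,p_N=\exp\bigl((b+o(1))\sqrt\lambda\bigr),\qquad\lambda\to\infty.
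\ee
For $b'>b$, take $\sqrt\lambda=2N/b'$ and keep only the $N$-th term. Using Stirling's formula and letting $b'\to b$, we obtain
\be\label{5.6}
\limsup_{N\to\infty}N\,p_N^{1/N}\leq\frac{e\,b^2}{4V}.
\ee
In particular, $\beta>0$ by (\ref{1.6}).

For the lower bound, normalize the terms of (\ref{5.5}) to be the distribution of a random integer $N_\lambda$. By (\ref{5.5}),
\[
\lambda^{-\frac12}\ln\mathbb E\,e^{tN_\lambda}\longrightarrow b\,(e^{t/2}-1),\qquad t\in\bbr.
\]
Chebyshev's inequality shows that $N_\lambda/\sqrt\lambda\to\frac b2$ in probability. Given a small $\delta>0$ and a large $N$, take $\sqrt\lambda=2(1+\delta)N/b$. The terms with index in $[N,(1+2\delta)N]$ then carry at least half of the sum (\ref{5.5}). One of them, with index $N'$, is therefore at least $\exp((b-o(1))\sqrt\lambda)$. Setting $\gamma_j:=j^jp_j$, we deduce that
\be\label{5.7}
\gamma_{N'}^{1/N'}\geq(1-C\delta)\frac{e\,b^2}{4V}.
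\ee
Subsets of a set in convex position are again in convex position. Hence $p_{N'}\leq p_Np_j$ with $j:=N'-N\leq2\delta N$. Since $\gamma_j\leq C^j$ by (\ref{1.6}),
\[
\gamma_{N'}\leq\frac{(N')^{N'}}{N^Nj^j}\,\gamma_j\gamma_N\leq e^{CN\delta\ln(1/\delta)}\gamma_N.
\]
Combining this with (\ref{5.7}) and letting $\delta\to0$ proves (\ref{1.7}), with $c_*=\frac14e\beta^2$.

Finally, let $\mathcal K'\subset\mathcal K$ consist of the sets at Hausdorff distance at least $\eta$ from $K_*$. This family is compact, and we may assume that it is nonempty. By Theorem \ref{T2} and upper semicontinuity, $b_1:=\beta\max_{\mathcal K'}\cA<b$. Let $p_N'$ be the probability that the $N$ points are the vertices of a member of $\mathcal K'$. Lemma \ref{L51} and the argument for (\ref{5.6}) give $\limsup N(p'_N)^{1/N}\leq eb_1^2/(4V)$. Therefore
\[
\limsup_{N\to\infty}\Bigl(\frac{p'_N}{p_N}\Bigr)^{1/N}\leq\Bigl(\frac{b_1}b\Bigr)^2<1,
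\]
which is the asserted exponential decay. \hfill$\Box$

\begin{rmk}
We do not claim that the exponent $4$ in (\ref{1.4}) is optimal, and we have not computed $c_*$. The sum of squares in (\ref{3.2}) and the count of saddle points in Proposition \ref{P32} both use $n=2$. Our method leaves the uniqueness problem open in $\bbr^{n+1}$ for $n\geq3$.
\end{rmk}

\end{document}
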